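\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Defn}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Hypo}[equation]{Hypothesis}
\newtheorem{Results}[equation]{Results}
\newtheorem{Cons}[equation]{Consequences}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\cR{\mathcal R}\def\cC{\mathcal C}\def\cV{\mathcal V}
\def\cW{\mathcal W}\def\cO{\mathcal O}
\def\s{\mathfrak s}\def\t{\mathfrak t}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
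\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Standard bases and multiplicity one\\ for the finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite unitary group, or a finite orthogonal or symplectic group of odd characteristic. We construct an orthogonal basis of every irreducible $\C G$-module. For unitary and orthogonal groups this is a Gelfand--Tsetlin basis, labelled by tableaux and determined by central idempotents together with explicit analogues of Murphy's operators. We also prove a modular branching theorem: at unitary primes, every simple module in a unipotent block of $G$ has multiplicity free socle on restriction to the stabilizer of a vector (anisotropic, unless $G$ is symplectic).
\end{abstract}

\section{Introduction}

Young's seminormal basis of a Specht module exists because restriction from $\mathfrak S_n$ to $\mathfrak S_{n-1}$ is multiplicity free. It is labelled by standard tableaux, and it diagonalizes the Jucys--Murphy operators \cite{Mu,OV}. Gelfand and Tsetlin \cite{GT} obtained bases for the compact unitary and orthogonal groups from the same principle. One would like to have bases of this kind for the finite groups of Lie type.

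For the unipotent Specht modules of $GL_n(q)$ the problem was posed by Dipper and James \cite{DJ}. It was solved for two part partitions in \cite{BDJL}. Guo \cite{Guo} and Dipper and Guo \cite{DG} explained that solution by decomposing permutation modules on flags under the unitriangular group, as a step towards the general case. Recently Andrews \cite{An}, building on \cite{Ja}, gave a basis for all partitions. Over $\C$ there is moreover an orthogonal basis of every irreducible $GL_n(q)$-module, because the chain of general linear groups becomes multiplicity free once the mirabolic subgroups are inserted \cite[\S13]{Z}.

For the finite unitary and orthogonal groups restriction to the next smaller group is not multiplicity free either, and there is no mirabolic subgroup to insert. We know of no earlier construction of bases for these groups, or for the symplectic groups, in arbitrary rank. Our main goal is to give one. We replace the missing subgroups by elements of the group algebra, which are sums of idempotents over the isotropic subspaces of a hyperplane. For unitary and orthogonal groups we compute their eigenvalues and show that, together with the centres of the group algebras in the chain, they generate a maximal commutative subalgebra. This gives a complete set of primitive idempotents of $\C G$ and a standard basis of every irreducible module (Theorem \ref{main}). For symplectic groups we obtain bases by a recursion (Theorem \ref{spbasis}).

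Our second result concerns characteristic $\ell\nmid q$. Kleshchev \cite{Kl} proved that the restriction of a simple $\mathfrak S_n$-module to $\mathfrak S_{n-1}$ has multiplicity free socle, and modular branching for $GL_n(q)$ is treated in \cite{BDK} by means of $q$-Schur algebras. For the other classical groups $q$-Schur algebras describe the linear primes \cite{GH}, but not the unitary primes. We prove the analogue of Kleshchev's theorem for unipotent blocks at all unitary primes (Theorem \ref{modular}).

Both results rest on the fact that multiplicities greater than one are caused only by cuspidal characters of general linear groups which are not self-dual. The ordinary multiplicities are the subject of the finite Gan--Gross--Prasad problem \cite{GGP}. They have been computed from Deligne--Lusztig theory and the theta correspondence, under restrictions on $q$, by Reeder \cite{Re}, Liu and Wang \cite{LW} and Wang \cite{Wa}; see \cite{LiW} for a recent account, and \cite{HZ} for the Steinberg character. Theorem \ref{branch} is a form of that branching law, and we do not claim it as new. We prove it by a positivity argument, because we need it for all $q$ under consideration. Its cuspidal case follows \cite[\S5]{GGP}, and the use of derivatives and auxiliary cuspidal characters in section \ref{s4} is modelled on \cite{MW}.

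Our bases are defined over $\C$, and we do not obtain closed formulas for the matrices of generators. Orthogonal and symplectic groups of even characteristic are not treated.

Sections \ref{s2} and \ref{s3} collect facts on mirabolic subgroups and Harish-Chandra series. In sections \ref{s4} and \ref{s5} we let the stabilizer of a vector act on isotropic subspaces and derive the branching law. Section \ref{s6} contains the modular theorem and section \ref{s7} the bases.

\section{Mirabolic subgroups}\label{s2}

Let $E$ be a field with $Q$ elements and $GL_a=GL_a(E)$. Except in section \ref{s6} modules are complex, and we identify them with their characters. Let $\cR$ be the direct sum of the groups of virtual characters of the $GL_a$, $a\geqslant0$. It is a commutative graded ring under Harish-Chandra induction $\circ$. We write $|\alpha|=a$ if $\alpha$ belongs to $GL_a$, and $\alpha^\perp$ for the adjoint of multiplication by $\alpha$. Let $\cC$ be the set of irreducible cuspidal characters of all $GL_a$, $a\geqslant1$, and let $\Lambda$ be the ring of symmetric functions.

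Let $X$ be an $E$-space of dimension $a$ and $\xi\neq0$ a linear form on $X$. The stabilizer $M(X,\xi)\cong M_a$ of $\xi$ in $GL(X)$ is the {\bf mirabolic subgroup}. Let $\Gamma_j$ be the $M_j$-module induced from a generic linear character $\psi_j$ of the unitriangular group. If $Y\subseteq\ker\xi$ has codimension $j$ in $X$, its stabilizer in $M_a$ maps onto $GL(Y)\times M_j$. We denote by $I_j(\kappa)$ the $M_a$-module induced from the module $\kappa\otimes\Gamma_j$ of this stabilizer.

\begin{Results}[{\cite[\S\S9, 13]{Z}}]\label{GL}\leavevmode
\begin{enumerate}
\item[1)] $\cR=\bigotimes_{\tau\in\cC}\Lambda_\tau$ with $\Lambda_\tau\cong\Lambda$. The irreducible characters are the products $\prod_\tau\tau_{\lambda(\tau)}$ of Schur functions. We choose the labelling so that the {\bf generic} characters are those for which all $\lambda(\tau)$ are columns. The Gelfand--Graev character of $GL_j$ is the sum of its generic characters.
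\item[2)] The $I_j(\kappa)$ with $1\leqslant j\leqslant a$ and $\kappa\in\Irr GL_{a-j}$ are the distinct irreducible $M_a$-modules. Any $M_a$-module $N$ is $\bigoplus_jI_j(N^{(j)})$. Here the {\bf derivative} $N^{(j)}$ is the $\psi_j$-eigenspace of the group of upper unitriangular matrices whose off-diagonal entries lie in the last $j$ columns.
\item[3)] Put $\alpha^{(0)}=\alpha$ and $D\alpha=\sum_{j\geqslant0}\alpha^{(j)}$. Then $D=\sum_{\gamma\text{ generic}}\gamma^\perp$ is a ring endomorphism of $\cR$, and $D\tau_\lambda$ is the sum of the $\tau_\nu$ such that $\lambda/\nu$ is a vertical strip. So $D\alpha$ is multiplicity free for irreducible $\alpha$, we have $D\tau=\tau+1$, and $Dp_r=p_r+(-1)^{r-1}$ for the power sums $p_r\in\Lambda_\tau$.
\item[4)] Restriction of irreducible modules from $GL_a$ to $M_a$, and from $M_a$ to $GL_{a-1}$, is multiplicity free.
\end{enumerate}
\end{Results}

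Let $\rho\in\Irr GL_k$ and let $Y\subseteq X$ have dimension $k$. The elements of $GL(X)$ which stabilize $Y$ and act trivially on $X/Y$ form a group with irreducible character $g\mapsto\rho(g|_Y)$. Let $e^X_{Y,\rho}$ be the corresponding central idempotent of its group algebra. For irreducible $\kappa\in\cR$ put
\begin{equation}\label{z}
z_\rho(\kappa)=\frac{\dim(\rho\circ\rho^\perp\kappa)}{\dim\kappa}.
\end{equation}
Note that $z_\rho(\kappa)=\delta_{\rho\kappa}$ if $|\kappa|\leqslant|\rho|$.

\begin{Lemma}\label{scalar}
The element $\sum_{Y\subseteq X}e^X_{Y,\rho}$ acts on $\alpha\in\Irr GL(X)$ by $z_\rho(\alpha)$. The element $\sum_{Y\subseteq\ker\xi}e^X_{Y,\rho}$ acts on the irreducible module $I_j(\kappa)$ by $z_\rho(\kappa)$.
\end{Lemma}
\begin{proof}
The two elements are central in $\C GL(X)$ and $\C M(X,\xi)$ respectively, so it suffices to compute traces. The first trace is $\qb ak\dim\rho\,\dim\rho^\perp\alpha=\dim(\rho\circ\rho^\perp\alpha)$.

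The second sum is empty unless $k<a$. In that case $e^X_{Y,\rho}I_j(\kappa)=\rho\otimes N$ for a module $N$ of the mirabolic subgroup of $GL(X/Y)$. The description of derivatives as eigenspaces gives $N^{(i)}=\rho^\perp(I_j(\kappa)^{(i)})$, so $N=I_j(\rho^\perp\kappa)$. With $m=|\kappa|$ we have $\dim I_j(\kappa)=\qb{a-1}m\dim\kappa\,\dim\Gamma_j$. The claim follows from $\qb{a-1}k\qb{a-k-1}{m-k}=\qb{a-1}m\qb mk$.
\end{proof}

\section{Harish-Chandra series}\label{s3}

\begin{Hypo}
From now on $V$ is a non-degenerate space over $E$ of one of the following kinds, and $G(V)$ is its full isometry group:
\begin{enumerate}
\item[(U)] $E=\F_{q^2}$ and $V$ is hermitian;
\item[(O)] $E=\F_q$, $q$ is odd and $V$ is orthogonal;
\item[(S)] $E=\F_q$, $q$ is odd and $V$ is symplectic.
\end{enumerate}
\end{Hypo}

Isotropic subspaces are understood to be totally isotropic. The stabilizer $P_X$ of such a subspace $X$ maps onto $GL(X)\times G(X^\perp/X)$ with kernel $U_X$. We write $\alpha\rtimes\pi$ for the module induced from the $P_X$-module $\alpha\otimes\pi$. Thus
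\begin{equation}\label{fibres}
\alpha\rtimes\pi=\bigoplus\nolimits_XF_X,\qquad F_X\cong\alpha\otimes\pi,
\end{equation}
an orthogonal sum over the isotropic subspaces of dimension $|\alpha|$. A {\bf tower} $\cV$ consists of the isometry classes of spaces with given anisotropic kernel. Let $K(\cV)$ be the $\Q$-space with orthonormal basis $\bigcup_{V\in\cV}\Irr G(V)$. It is an $\cR$-module under $\rtimes$, and we denote the adjoint of $\alpha$ by $\alpha^\perp$ again. We call $\pi$ {\bf cuspidal} if $\tau^\perp\pi=0$ for all $\tau\in\cC$.

For $\tau\in\cC$ let $\tau^*(g)=\tau(\bar g^{-t})$, where the bar is the field automorphism of order two in case (U) and the identity otherwise. We call $\tau$ {\bf self-dual} if $\tau=\tau^*$. We fix a set $\cC^+$ containing one member of each pair $\{\tau,\tau^*\}$ with $\tau\neq\tau^*$.

\begin{Results}[{\cite{HL1,HL2}; see also \cite{vL}}]\label{HC}
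Every irreducible $\pi$ is a constituent of some $\alpha\rtimes\pi_c$ for a unique irreducible cuspidal $\pi_c$. The characters with given $\pi_c$ span an $\cR$-module
\[
\bigotimes\nolimits_{\tau\in\cC^+}\Lambda\ \otimes\ \bigotimes\nolimits_{\tau=\tau^*}\big(\Lambda(x_1)\otimes\Lambda(x_2)\big),
\]
in which they are the products of Schur functions. For $\tau\in\cC^+$, a function $f$ in $\Lambda_\tau$ or $\Lambda_{\tau^*}$ acts on the factor at $\tau$ by multiplication with $f$. For $\tau=\tau^*$ it acts by multiplication with $f[x_1+x_2]$.
\end{Results}

This is the comparison theorem for the relative Weyl groups, which are products of symmetric and hyperoctahedral groups since we use full isometry groups. No cocycle occurs: the stabilizer of a cuspidal pair is the direct product of an isometry group and of wreath products of groups $GL_d$ or $GL_d.2$, so the cuspidal character extends to it.

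Thus $\pi$ is labelled by $\pi_c$, a partition for each $\tau\in\cC^+$, and a pair of partitions for each self-dual $\tau$. For any $\pi_c$ and any self-dual $\tau$ we are free to interchange $x_1$ and $x_2$.

\begin{Defn}
An irreducible $\alpha\in\cR$ is {\bf positive} if it lies in $\bigotimes_{\tau\in\cC^+}\Lambda_\tau$; this includes $\alpha=1$. An irreducible character of $G(V)$ is {\bf elliptic} if its partitions at all $\tau\in\cC^+$ are empty.
\end{Defn}

Unipotent characters and cuspidal characters are elliptic. By \ref{HC} every irreducible $\pi$ is uniquely of the form $\alpha\rtimes\pi^\circ$ with $\alpha$ positive and $\pi^\circ$ elliptic, and
\begin{equation}\label{skew}
\rho^\perp(\alpha\rtimes\pi^\circ)=(\rho^\perp\alpha)\rtimes\pi^\circ\quad\text{for positive }\rho.
\end{equation}

\section{Vector stabilizers acting on isotropic subspaces}\label{s4}

We shall define operators $B_j:K(\cV)\to K(\cW)$, $j\in\Z$, between two towers, and determine how they commute with $\cR$.

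Consider first the cases (U) and (O). Fix $c\in\F_q^*$ and a tower $\cV$. Let $\cW$ be the tower containing $v^\perp$ for all $v\in V\in\cV$ with $(v,v)=c$. Let $X$ be isotropic and $\xi\neq0$ a linear form on $X$. Then $U_X$ is transitive on the vectors $v$ with $(v,v)=c$ and $(\,\cdot\,,v)|_X=\xi$. Hence, for given $v$, the isotropic subspaces $X\not\subseteq v^\perp$ of given dimension form one $G(v^\perp)$-orbit, and the stabilizer of $X$ maps onto $M(X,\xi)\times G(X^\perp/X)$.

\begin{Defn}
In cases (U) and (O) let $B_0$ be restriction from $G(V)$ to $G(v^\perp)$, or zero if $V$ has no vector $v$ with $(v,v)=c$. For $j\geqslant1$ add $j$ hyperbolic planes to $V$, and choose in the resulting space such a vector $v$ and an isotropic $X\not\subseteq v^\perp$ of dimension $j$. Let $B_j\pi$ be the $G(v^\perp)$-module induced from the module $\Gamma_j\otimes\pi$ of the stabilizer of $X$.
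\end{Defn}

In case (S) let $\cW$ be a second copy of the symplectic tower $\cV$. Fix a nontrivial character of $(\F_q,+)$ and let $\omega$ denote the associated Weil modules. Let $\eta$ be the quadratic character of the determinant. By \cite{Ge} the restriction of $\omega$ to $P_X$ is $\bigoplus_{\xi\in X^*}\eta\otimes\omega_\xi$. The summands are the eigenspaces of the subgroup $X$ of the Heisenberg group, and $P_X$ permutes them. The module $\omega_0$ is the Weil module of $G(X^\perp/X)$. For $\xi\neq0$ the stabilizer $P_{X,\xi}$ of $\xi$ acts on $(\ker\xi)^\perp/\ker\xi$ as the stabilizer of a vector, and $\omega_\xi$ is a Heisenberg--Weil module of that group, extending $\omega_0$.

\begin{Defn}
In case (S) put $B_0\pi=\omega\otimes\pi$. For $j\geqslant1$ let $B_j\pi$ be induced from the $P_{X,\xi}$-module $\Gamma_j\otimes\omega_\xi\otimes\pi$, where $\dim X=j$ and $\xi\neq0$. On $K(\cW)$ we twist the action of $\cR$ by $\alpha\mapsto\alpha\otimes\eta$, and there the symbols $\rtimes$ and $\perp$ and all labels refer to the twisted action.
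\end{Defn}

The twist commutes with $D$ and with $*$. So \ref{HC} remains valid, and the elliptic characters are unchanged.

\begin{Lemma}\label{mackey}
$B_0(\alpha\rtimes\pi)=\bigoplus_{j\geqslant0}\alpha^{(j)}\rtimes B_j\pi$.
\end{Lemma}
\begin{proof}
In cases (U) and (O) we use (\ref{fibres}). The $X\subseteq v^\perp$ form at most one orbit, by Witt's theorem, and contribute $\alpha\rtimes B_0\pi$. For $X\not\subseteq v^\perp$ we have $F_X=\bigoplus_{j\geqslant1}I_j(\alpha^{(j)})\otimes\pi$. The $j$-th summand is induced from the joint stabilizer in $G(v^\perp)$ of $X$ and of a subspace $Y\subseteq X\cap v^\perp$ of codimension $j$ in $X$. This group contains the unipotent radical of the parabolic subgroup $P_Y\cap G(v^\perp)$, which acts trivially. Inducing first to that parabolic subgroup gives $\alpha^{(j)}\otimes B_j\pi$, as required.

In case (S) the module is induced from $\bigoplus_\xi(\alpha\otimes\eta)\otimes\omega_\xi\otimes\pi$. The term $\xi=0$ contributes $\alpha\rtimes B_0\pi$. The forms $\xi\neq0$ form one $P_X$-orbit, and we argue as before with $Y\subseteq\ker\xi$.
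\end{proof}

We call the summand with $j=0$ the {\bf closed part}. Interchanging the towers, and replacing $c$ by $-c$ or $\omega$ by $\bar\omega$, we obtain operators $B_j':K(\cW)\to K(\cV)$ for $j\geqslant0$. Put $\epsilon=1$ in cases (U) and (O), and $\epsilon=0$ in case (S). In the first two cases $B_1$ is induction from $G(V)$ to $G(V\oplus\langle-c\rangle)$, which is adjoint to $B_0'$. In case (S) the operator $B_0$ is adjoint to $B_0'$. We may therefore define $B_j$ and $B_j'$ for all $j\in\Z$ by requiring
\[
B_j\ \text{ is adjoint to }\ B'_{\epsilon-j}.
\]
Let $\chi\in\cR$ be the trivial character of $GL_1$.

\begin{Lemma}\label{jacobi}
In case (S) we have $[\chi^\perp,B_1]=B_0$.
\end{Lemma}
\begin{proof}
Here $B_1\pi=\Ind_H^G(\tilde\omega\otimes\pi)$, where $H$ is the stabilizer of a vector $v\neq0$ and $\tilde\omega$ is a Heisenberg--Weil module. We compute $\langle B_1\pi,\chi\rtimes\sigma\rangle$ from the $H$-orbits on lines $X$.

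The line $\langle v\rangle$ contributes nothing, since the centre of the Heisenberg group acts trivially on its fibre. The lines outside $v^\perp$ form one orbit, with stabilizer the symplectic group of $\langle v,X\rangle^\perp$, and contribute $\langle\omega\otimes\pi,\sigma\rangle$. The remaining lines form at most one orbit. For these, $H\cap U_X$ is generated by the subgroup $X$ of the Heisenberg group and the group $U_X$ of $G(v^\perp/v)$. Its fixed points on $\tilde\omega\otimes\pi$ are $\eta\otimes\tilde\omega_0\otimes\pi^{U_X}$, where $\tilde\omega_0$ is the Heisenberg--Weil module for $X^\perp/X$. So this orbit contributes $\langle B_1\chi^\perp\pi,\sigma\rangle$.
\end{proof}

\begin{Prop}\label{commute}
$B_j\alpha=\sum_{i\geqslant0}\alpha^{(i)}B_{j+i}$ for all $j\in\Z$ and $\alpha\in\cR$, and likewise for the $B_j'$.
\end{Prop}
\begin{proof}
For $j=0$ this is \ref{mackey}. For $j\geqslant1$ choose $\gamma\in\cC$ with $|\gamma|=j$. Applying \ref{mackey} to $\gamma$ and to $\gamma\circ\alpha$ we get
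\[
\gamma B_0\alpha+B_j\alpha=B_0\gamma\alpha=\gamma\sum\nolimits_i\alpha^{(i)}B_i+\sum\nolimits_i\alpha^{(i)}B_{j+i},
\]
and the first terms cancel. In particular $[B_j,\chi]=B_{j+1}$ for $j\geqslant0$. Taking adjoints in the same relation for $B'$, and using \ref{jacobi}, we obtain
\begin{equation}\label{down}
[\chi^\perp,B_j]=B_{j-1}
\end{equation}
for $j\leqslant1$. Let $f$ be a power sum in some $\Lambda_\tau$. By \ref{HC} the commutator $[\chi^\perp,f]$ is a scalar, and it is the same on both towers. So for $j<0$ the Jacobi identity gives
\begin{equation}\label{jac}
[B_j,f]=[\chi^\perp,[B_{j+1},f]].
\end{equation}
Take $f=\chi$. Downward induction yields $[B_j,\chi]=[\chi^\perp,B_{j+2}]=B_{j+1}$ for all $j<0$. The same holds for $B'$, and hence (\ref{down}) holds for all $j$.

For general $f$ we have $Df=f+d$ with $d=\pm1$. Now (\ref{jac}) and (\ref{down}) give $[B_j,f]=dB_{j+|f|}$ for all $j$, again by downward induction. This is the claim for $f$. It follows for all $\alpha$, because the power sums generate $\Q\otimes\cR$ and $D$ is multiplicative.
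\end{proof}

For characters $\pi$ of $G(V)$ and $\sigma$ of $G(W)$, where $V\in\cV$ and $W\in\cW$, put $m(\pi,\sigma)=\langle B_j\pi,\sigma\rangle$, with $j$ given by $\dim W=\dim V+2j-\epsilon$. This is a non-negative integer, and its definition is symmetric in the two towers. Extending $m$ bilinearly, we may restate \ref{commute} as
\begin{equation}\label{m}
m(\alpha\rtimes\pi,\sigma)=m(\pi,(D\alpha)^\perp\sigma),\qquad
m(\pi,\alpha\rtimes\sigma)=m((D\alpha)^\perp\pi,\sigma).
\end{equation}

\section{Elliptic characters}\label{s5}

\begin{Results}\label{padic}
Over a finite extension of $\Q_p$ the following hold.
\begin{enumerate}
\item[1)] \cite{AGRS} Let $\mathbf G$ and $\mathbf H$ be the isometry groups of a non-degenerate hermitian or orthogonal space and of a non-degenerate hyperplane. Then $\dim\Hom_{\mathbf H}(\Pi,\Sigma)\leqslant1$ for irreducible smooth representations $\Pi$ of $\mathbf G$ and $\Sigma$ of $\mathbf H$.
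\item[2)] \cite{Sun} Let $\Sigma$ be an irreducible smooth representation of a symplectic group $\mathbf H$, let $\Pi$ be a genuine irreducible smooth representation of its metaplectic cover $\mathbf G$, and let $\Omega$ be a Weil representation. Then $\dim\Hom_{\mathbf H}(\Pi\otimes\Omega,\Sigma)\leqslant1$.
\end{enumerate}
\end{Results}

In case (U) the next lemma is in \cite[\S5]{GGP}. We repeat the argument given there, which covers all three cases.

\begin{Lemma}\label{cusp}
If $\pi$ and $\sigma$ are irreducible and cuspidal, then $m(\pi,\sigma)\leqslant1$.
\end{Lemma}
\begin{proof}
By symmetry let $\dim W\geqslant\dim V$. Choose $\gamma\in\cC$ with $\dim V+2|\gamma|=\dim W+\epsilon$, and omit $\gamma$ if this forces $|\gamma|=0$. Since $\gamma^\perp\sigma=0$, (\ref{m}) gives $m(\pi,\sigma)=\langle B_0(\gamma\rtimes\pi),\sigma\rangle$.

Lift the spaces to self-dual lattices over a $p$-adic field with residue field $\F_q$, using the unramified quadratic extension in case (U). We obtain groups $\mathbf G$ and $\mathbf H$ as in \ref{padic}, with lattice stabilizers $K$ and $K_{\mathbf H}$ mapping onto the finite groups. In case (S) the cover splits over $K=K_{\mathbf H}$, and for a suitable additive character $\Omega$ contains $\omega$ as a $K$-submodule.

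Compact induction of an irreducible cuspidal character from a lattice stabilizer is irreducible and supercuspidal. Indeed, by the Cartan decomposition and cuspidality no other double coset supports an intertwiner (cf.\ \cite{MP}). Let $\Sigma$ and $\Pi_0$ be obtained in this way from $\sigma$ and $\pi$, with $\Pi_0$ genuine in case (S). Lift $\gamma$ to a unitary supercuspidal representation $\tilde\gamma$, and twist by an unramified character so that $\tilde\gamma$ is not self-dual. The representation $\Pi$ parabolically induced from $\tilde\gamma\otimes\Pi_0$ is unitary, and by Bruhat theory it has only scalar endomorphisms. So it is irreducible. It contains $\gamma\rtimes\pi$ as a $K$-submodule.

Let $\Pi'$ be $\Pi$, or $\Pi\otimes\Omega$ in case (S). Then
\[
m(\pi,\sigma)\leqslant\dim\Hom_{K_{\mathbf H}}(\sigma,\Pi')=\dim\Hom_{\mathbf H}(\Sigma,\Pi').
\]
As $\Sigma$ has compactly supported matrix coefficients, the $\Sigma$-isotypic part of $\Pi'$ is a direct summand. So the right hand side is at most $1$ by \ref{padic}.
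\end{proof}

Now fix a self-dual $\tau$ and elliptic characters $\pi_0,\sigma_0$ whose labels at $\tau$ are empty. Let $\pi_0[\lambda^1,\lambda^2]$ and $\sigma_0[\mu^1,\mu^2]$ be obtained by inserting pairs of partitions at $\tau$, and put
\[
A=\sum m\big(\pi_0[\lambda^1,\lambda^2],\sigma_0[\mu^1,\mu^2]\big)\,
s_{\lambda^1}(x_1)s_{\lambda^2}(x_2)s_{\mu^1}(y_1)s_{\mu^2}(y_2).
\]
Let $A_{a,b}$ be the part of degree $a$ in $x_1,x_2$ and of degree $b$ in $y_1,y_2$. By (\ref{m}) and \ref{HC},
\begin{equation}\label{rec}
\begin{split}
p_r[x_1+x_2]^\perp A_{a,b}&=p_r[y_1+y_2]A_{a-r,b-r}+(-1)^{r-1}A_{a-r,b},\\
p_r[y_1+y_2]^\perp A_{a,b}&=p_r[x_1+x_2]A_{a-r,b-r}+(-1)^{r-1}A_{a,b-r}.
\end{split}
\end{equation}
The same equations are satisfied by
\[
N=\exp\sum_{r\geqslant1}\frac1r\Big(p_r(x_1)p_r(y_1)+p_r(x_2)p_r(y_2)+(-1)^{r-1}\big(p_r(x_1)+p_r(y_2)\big)\Big).
\]
By the formulas of Cauchy and Pieri, a Schur coefficient of $N$ is $1$ if
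\begin{equation}\label{strips}
\lambda^1/\mu^1\ \text{ and }\ \mu^2/\lambda^2\ \text{ are vertical strips},
\end{equation}
and is $0$ otherwise. We abbreviate $p_1(x_i)$ and $p_1(y_i)$ to $x_i$ and $y_i$.

\begin{Lemma}\label{rigid}
If $A_{0,0}=0$, then $A=0$. If $A_{0,0}=1$, then $A_{1,0}\in\{x_1,x_2\}$ and $A_{0,1}\in\{y_1,y_2\}$. If moreover $A_{1,0}=x_1$ and $A_{0,1}=y_2$, then $A=N$.
\end{Lemma}
\begin{proof}
A nonzero Schur positive function of positive degree is not annihilated by $p_1^\perp$. Together with (\ref{rec}) for $r=1$ this proves the first claim by induction, and the second is immediate from (\ref{rec}).

For the third we use induction on $a+b\geqslant2$. The difference $\Delta=A_{a,b}-N_{a,b}$ is annihilated by all $p_r[x_1+x_2]^\perp$ and $p_r[y_1+y_2]^\perp$. Hence
\[
\Delta=\sum\nolimits_{\mu\vdash b}f_\mu[x_1-x_2]\,s_\mu[y_1-y_2]
\]
with symmetric functions $f_\mu$ of degree $a$.

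{\bf Case 1:} $a\geqslant2$. The coefficient of $s_\mu(y_1)s_\emptyset(y_2)$ in $\Delta$ is $f_\mu[x_1-x_2]$. By (\ref{strips}), $N$ has no term with $\mu^2=\emptyset\neq\lambda^2$. So the parts of $f_\mu[x_1-x_2]$ of degrees $a$ and $a-1$ in $x_2$ are Schur positive. These parts are $f_\mu[-x_2]$ and $x_1\cdot(p_1^\perp f_\mu)[-x_2]$. Thus $g=(-1)^af_\mu$ and $-p_1^\perp g$ are both Schur positive, which forces $g=0$.

{\bf Case 2:} $b\geqslant2$. This is symmetric, since $N$ has no term with $\lambda^1=\emptyset\neq\mu^1$.

{\bf Case 3:} $a=b=1$. Here $A_{1,1}=x_1y_1+x_2y_2+x_1y_2+d(x_1-x_2)(y_1-y_2)$. Its coefficients are non-negative integers, so $d\in\{0,-1\}$. Suppose $d=-1$, that is $A_{1,1}=2x_1y_2+x_2y_1$.

Choose distinct $\gamma,\gamma'\in\cC^+$ such that $\pi_1=\gamma\rtimes\pi_0$ and $\sigma_1=\gamma'\rtimes\sigma_0$ belong to spaces with $\dim V=\dim W+\epsilon$. This is possible, as $\cC^+$ has at least two members for every large $GL_a$. By (\ref{m}), $m(\gamma\rtimes\pi,\gamma'\rtimes\sigma)=m(\pi,\sigma)$ for elliptic $\pi$ and $\sigma$. So $\sigma_1$ embeds in $B_0\pi_1$, and this gives a submodule $\Sigma=\tau\rtimes\sigma_1$ of the closed part of $B_0\Pi$, where $\Pi=\tau\rtimes\pi_1$. Write $\Pi=\Pi_1\oplus\Pi_2$ with non-isomorphic irreducible summands. By our assumption each of the two constituents of $\Sigma$ occurs in only one of $B_0\Pi_1$ and $B_0\Pi_2$. Therefore every endomorphism of $\Pi$ preserves $\Sigma$.

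Call isotropic subspaces $X,X'$ of dimension $|\tau|$ opposite if $X'\cap X^\perp=0$. Since $\tau=\tau^*$, the fibres $F_X$ and $F_{X'}$ of $\Pi$ are then isomorphic under $P_X\cap P_{X'}$. The opposite pairs form one orbit. So $\Pi$ has an endomorphism $T$ whose component $F_X\to F_{X'}$ is bijective for every opposite pair.

In cases (U) and (O) take $X\subseteq v^\perp$ and an opposite $X'\not\subseteq v^\perp$; one is obtained from an opposite subspace inside $v^\perp$ by applying an element of $U_X$ which moves $v$. Then $\Sigma\cap F_X\neq0$, and $T$ maps its nonzero elements outside the closed part. In case (S) the closed part is $\bigoplus_XF_X\otimes\omega^X$, where $\omega^X$ is the fixed space of the subgroup $X$ of the Heisenberg group. Opposite subspaces generate a group containing the centre, so $\omega^X\cap\omega^{X'}=0$. Again $T\otimes1$ maps the nonzero elements of $\Sigma\cap(F_X\otimes\omega^X)$ outside the closed part. This contradiction shows $d=0$.
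\end{proof}

\begin{Theorem}\label{branch}\leavevmode
\begin{enumerate}
\item[1)] Let $\pi_c,\sigma_c$ be irreducible and cuspidal. The pairs of partitions in their series can be ordered so that the following holds for all elliptic $\pi^\circ,\sigma^\circ$ in these series: $m(\pi^\circ,\sigma^\circ)=1$ if $m(\pi_c,\sigma_c)=1$ and (\ref{strips}) holds at every self-dual $\tau$, and $m(\pi^\circ,\sigma^\circ)=0$ otherwise.
\item[2)] For positive $\kappa,\beta$ we have $m(\pi^\circ,\kappa^\perp(\beta\rtimes\sigma^\circ))=\langle D\beta,\kappa\rangle\,m(\pi^\circ,\sigma^\circ)\leqslant1$.
\end{enumerate}
\end{Theorem}
\begin{proof}
1) We insert the labels for one $\tau$ at a time. If $m(\pi_c,\sigma_c)=0$, the first claim of \ref{rigid} applies at each step. Otherwise $m(\pi_c,\sigma_c)=1$ by \ref{cusp}, and for each $\tau$ we choose the order so that $m(\pi_c[\emptyset,(1)],\sigma_c)=m(\pi_c,\sigma_c[(1),\emptyset])=0$. By the first claim of \ref{rigid} these zeros persist when labels are inserted at other self-dual characters. So at each step \ref{rigid} gives $A=A_{0,0}N$.

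2) Let $\beta'$ be positive. Every term of $D\beta'$ of positive degree has adjoint vanishing on $\pi^\circ$. So (\ref{m}) gives $m(\pi^\circ,\beta'\rtimes\sigma^\circ)=\langle D\beta',1\rangle\,m(\pi^\circ,\sigma^\circ)$. Now use (\ref{skew}) and $\langle D\kappa^\perp\beta,1\rangle=\langle D\beta,\kappa\rangle\leqslant1$, which follows from \ref{GL} 3).
\end{proof}

Let $G=G(V)$ and let $H$ be the stabilizer of a vector $v$, which is anisotropic in cases (U) and (O) and nonzero in case (S).

In case (S) we need the irreducible $H$-modules. Choose a basis $v=v_1,\dots,v_n$ of a maximal isotropic subspace and put $X_j=\langle v_1,\dots,v_j\rangle$. Let $S_j\leqslant H$ consist of the elements which act unitriangularly on $v_1,\dots,v_j$. It acts on $X_{j-1}^\perp/X_{j-1}$ as the stabilizer of $v_j$. Let $\tilde\omega_t$, $t\in\F_q^*$, be the Heisenberg--Weil modules of that stabilizer, indexed by their central characters, and let $\tilde\omega_t$ be trivial for $t=0$. Then every irreducible $H$-module is one of the irreducible modules
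\begin{equation}\label{irrH}
\Ind_{S_j}^H(\psi_j\otimes\tilde\omega_t\otimes\sigma),\qquad1\leqslant j\leqslant n,\quad t\in\F_q,\quad\sigma\in\Irr G(X_j^\perp/X_j).
\end{equation}
Indeed, if the centre of the Heisenberg subgroup of $H$ acts nontrivially, or if the whole Heisenberg subgroup acts trivially, we have $j=1$. Otherwise the module lies over the single orbit of nontrivial linear characters of that subgroup. By Clifford theory it then corresponds to an irreducible module of the stabilizer of $v_2$ in $G(X_1^\perp/X_1)$, and we continue by induction.

\begin{Cor}\label{free}
If $\pi$ is elliptic, then $\Res^G_H\pi$ is multiplicity free.
\end{Cor}
\begin{proof}
By \ref{branch} 2) with $\kappa=1$ we have $m(\pi,\sigma)\leqslant1$ for all irreducible $\sigma$. This settles (U) and (O). In case (S) we induce (\ref{irrH}) to $G$. For $t\neq0$ we obtain $B_j'\sigma$ for a suitable choice of $\omega$, and the same bound applies. For $t=0$ we obtain $\sum\gamma\rtimes\sigma$, summed over the generic $\gamma$ with $|\gamma|=j$. If $\pi$ occurs in $\gamma\rtimes\sigma$, then $\gamma$ involves only self-dual $\tau$, so $\gamma$ is determined by the sizes of the labels of $\pi$ and $\sigma$. Finally, multiplication by $e_i[x_1+x_2]=\sum_he_h(x_1)e_{i-h}(x_2)$ is multiplicity free by Pieri's formula.
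\end{proof}

\section{Unitary primes}\label{s6}

We keep $G$ and $H$ as in \ref{free}. Let $\ell\nmid q$ be a prime and let $(K,\cO,k)$ be an $\ell$-modular system which is large enough for $G$ and its subgroups. As in \cite{GH}, an odd $\ell$ is {\bf unitary} if $-q$ has odd order modulo $\ell$ in case (U), and if $q$ has even order modulo $\ell$ in cases (O) and (S). A block is {\bf unipotent} if it contains a unipotent character or, in case (O), covers such a block of $SO(V)$.

\begin{Lemma}\label{blocks}
If $\ell$ is unitary, all irreducible characters in unipotent $\ell$-blocks are elliptic.
\end{Lemma}
\begin{proof}
By \cite{BM} such a character $\pi$, or in case (O) each constituent of its restriction to $SO(V)$, lies in the Lusztig series of an $\ell$-element. Suppose $\tau^\perp\pi\neq0$. Harish-Chandra induction respects Lusztig series, so $\tau$ is labelled by the orbit $\{x^{Q^i}\}$ of an element $x\in\bar\F_q^*$ of some order $\ell^r$. The character $\tau^*$ is labelled by $x^{-q}$ in case (U) and by $x^{-1}$ otherwise. In case (U), $-q$ has odd order modulo $\ell^r$ and hence is a power of $Q=(-q)^2$. In the other cases $Q=q$ has even order in the cyclic group $(\Z/\ell^r)^*$, so $-1$ is a power of $Q$. Thus $\tau=\tau^*$.
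\end{proof}

\begin{Lemma}\label{iota}
There is an anti-involution $\iota$ of $G$ which preserves $H$ and fixes all irreducible characters of $G$ and of $H$.
\end{Lemma}
\begin{proof}
In case (U) take transposition in an orthonormal basis containing a multiple of $v$. Similar elements of a finite unitary group are conjugate, so the claim holds. In case (O) take inversion, which works because every element is a product of two involutions \cite{Wo}.

In case (S) extend $v_1,\dots,v_n$ to a symplectic basis. Let $\delta$ be the diagonal involution which multiplies the form by $-1$ and satisfies $\delta v_i=(-1)^{i-1}v_i$, and put $\iota(g)=\delta g^{-1}\delta$. Every element of a symplectic group is inverted by a similitude with multiplier $-1$ \cite{Wo}, so $\iota$ fixes the classes of $G$. Conjugation by $\delta$ preserves $S_j$ and takes each of $\psi_j$, $\tilde\omega_t$ and $\sigma$ to its complex conjugate. Hence $\iota$ fixes the characters (\ref{irrH}).
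\end{proof}

We use the argument of Gelfand and Kazhdan \cite{GK} in both directions. Multiplicity one over $K$ implies that invariant functions are symmetric under $\iota$. This symmetry survives reduction modulo $\ell$, where it implies multiplicity one again.

\begin{Theorem}\label{modular}
Let $b$ be a block idempotent of $\cO G$ all of whose irreducible characters are elliptic. By \ref{blocks} this holds for every unipotent block if $\ell$ is unitary. Let $L$ be a simple $bkG$-module and $L'$ any simple $kH$-module. Then
\[
\dim\Hom_{kH}(L',L)\leqslant1\quad\text{and}\quad\dim\Hom_{kH}(L,L')\leqslant1.
\]
So the socle and the head of $\Res^G_HL$ are multiplicity free.
\end{Theorem}
\begin{proof}
By \ref{free} the centralizer $(bKG)^H$ is spanned by the products $e_\pi e_\sigma$ of central primitive idempotents of $bKG$ and $KH$. By \ref{iota} these are fixed by $\iota$, so $\iota$ is the identity on $(b\cO G)^H$. Both $(\cO G)^H$ and $(kG)^H$ are spanned by the sums over $H$-conjugacy classes in $G$. Hence $(b\cO G)^H$ maps onto $(bkG)^H$, and $\iota$ is the identity on $(bkG)^H$.

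Since $\iota$ fixes all Brauer characters, $L$ and $L'$ carry non-degenerate bilinear forms with $(gx,y)=(x,\iota(g)y)$. By Schur's lemma each form is symmetric or skew symmetric. We denote adjoints by $\dagger$. Let $\phi_1,\phi_2:L'\to L$ be nonzero $kH$-homomorphisms and put $f(g)=\tr_L(g\phi_1\phi_2^\dagger)$. Then $\sum_gf(g^{-1})g$ lies in $(bkG)^H$, and therefore
\[
\tr_L(g\phi_1\phi_2^\dagger)=f(\iota(g))=\tr_L(g^\dagger\phi_1\phi_2^\dagger)=\pm\tr_L(g\phi_2\phi_1^\dagger)
\]
for all $g\in G$, with a sign independent of $g$. The group algebra maps onto $\End_k(L)$, so $\phi_1\phi_2^\dagger=\pm\phi_2\phi_1^\dagger$. The $\phi_i^\dagger$ are surjective, so $\phi_1$ and $\phi_2$ have the same image. By Schur's lemma they are proportional. The second inequality follows by taking adjoints.
\end{proof}

\section{Murphy operators and standard bases}\label{s7}

Assume case (U) or (O) unless stated otherwise. Choose an orthogonal basis $v_1,\dots,v_n$ of $V$, and put $V_i=\langle v_1,\dots,v_i\rangle$ and $G_i=G(V_i)$. Thus $G_{i-1}$ is the stabilizer of $v_i$ in $G_i$.

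\begin{Defn}
Let $\rho$ be positive. For an isotropic $Y\subseteq V_i$ of dimension $|\rho|$ let $P^Y=GL(Y)\ltimes U_Y$ be the group of elements of $G_i$ which stabilize $Y$ and act trivially on $Y^\perp/Y$. The {\bf Murphy operators} are
\[
Z_{i,\rho}=\sum_{Y\subseteq V_{i-1}}e_{Y,\rho}\in\C G_i,\qquad\text{where }\ e_{Y,\rho}=\frac{\dim\rho}{|P^Y|}\sum_{g\in P^Y}\overline{\rho(g|_Y)}\,g.
\]
\end{Defn}

The subspaces $Y$ lie in $V_{i-1}$, whereas the groups $P^Y$ are formed in $G_i$. Clearly $Z_{i,\rho}$ is self-adjoint and commutes with $G_{i-1}$. Let $\pi=\alpha\rtimes\pi^\circ\in\Irr G_i$ with $\alpha$ positive and $\pi^\circ$ elliptic, and write $\pi=\bigoplus F_X$ as in (\ref{fibres}).

\begin{Lemma}\label{local}
The idempotent $e_{Y,\rho}$ acts on $F_X=\alpha\otimes\pi^\circ$ as $e^X_{Y,\rho}\otimes1$ if $Y\subseteq X$, and as zero otherwise.
\end{Lemma}
\begin{proof}
If $Y\subseteq X$, then $P^Y$ stabilizes $X$ and acts trivially on $X^\perp/X$, and its image in $GL(X)$ is the group used to define $e^X_{Y,\rho}$. This proves the first claim. It follows that $\bigoplus_{X\supseteq Y}e_{Y,\rho}F_X$ has dimension $\dim\rho\cdot\dim((\rho^\perp\alpha)\rtimes\pi^\circ)$. On the other hand $e_{Y,\rho}\pi$ has dimension $\dim\rho\cdot\dim\rho^\perp\pi$. By (\ref{skew}) the two spaces coincide. Being an orthogonal projection, $e_{Y,\rho}$ annihilates the remaining fibres.
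\end{proof}

For a constituent $\kappa$ of $D\alpha$ we define a $G_{i-1}$-submodule $\pi(\kappa)$ of $\pi$. Let $\pi(\alpha)$ be the closed part $\bigoplus_{X\subseteq V_{i-1}}F_X$. If $j=|\alpha|-|\kappa|>0$, let $\pi(\kappa)$ be the sum over all $X\not\subseteq V_{i-1}$ of the isotypic components $I_j(\kappa)\otimes\pi^\circ$ of $F_X$. For all other positive $\kappa$ put $\pi(\kappa)=0$.

\begin{Prop}\label{split}
We have $\pi=\bigoplus_\kappa\pi(\kappa)$, and $Z_{i,\rho}$ acts on $\pi(\kappa)$ by the scalar $z_\rho(\kappa)$ of (\ref{z}). If $\kappa$ occurs in $D\alpha$, then $\pi(\kappa)$ is a multiplicity free $G_{i-1}$-module. Its constituents are the $\beta\rtimes\sigma^\circ\in\Irr G_{i-1}$ such that $\kappa$ occurs in $D\beta$ and $m(\pi^\circ,\sigma^\circ)=1$.
\end{Prop}
\begin{proof}
By \ref{local} the operator $Z_{i,\rho}$ acts on $F_X$ as $\sum_{Y\subseteq X\cap V_{i-1}}e^X_{Y,\rho}\otimes1$. So the eigenvalues are given by \ref{scalar}. As $D\alpha$ is multiplicity free, the proof of \ref{mackey} gives the decomposition and shows $\pi(\kappa)\cong\kappa\rtimes B_j\pi^\circ$ with $j=|\alpha|-|\kappa|$. The multiplicity of $\sigma$ in this module is $m(\pi^\circ,\kappa^\perp\sigma)$. Now apply \ref{branch} 2).
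\end{proof}

For positive $\kappa$ with $|\kappa|\leqslant i/2$ define $J_{i,\kappa}\in\C G_i$ by downward recursion on $|\kappa|$:
\[
J_{i,\kappa}=Z_{i,\kappa}-\sum_{|\kappa|<|\nu|\leqslant i/2}z_\kappa(\nu)\,J_{i,\nu}\qquad(\nu\text{ positive}).
\]
The matrix $(z_\rho(\kappa))$ is unitriangular. So by \ref{split}, $J_{i,\kappa}$ acts on every $\pi\in\Irr G_i$ as the orthogonal projection onto $\pi(\kappa)$.

\begin{Defn}
A {\bf standard tableau} of shape $\pi\in\Irr G_n$ is a sequence
\[
\t=(\pi_0,\kappa_1,\pi_1,\kappa_2,\dots,\kappa_n,\pi_n),\qquad\pi_i=\alpha_i\rtimes\pi_i^\circ\in\Irr G_i,\quad\pi_n=\pi,
\]
such that, for $1\leqslant i\leqslant n$, the character $\kappa_i$ occurs in $D\alpha_i$ and in $D\alpha_{i-1}$, and $m(\pi_i^\circ,\pi_{i-1}^\circ)=1$. Writing $e_{\pi_i}$ for the central idempotent of $\pi_i$ in $\C G_i$, we put
\[
E_\t=\prod_{i=1}^ne_{\pi_i}J_{i,\kappa_i}.
\]
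\end{Defn}

In terms of partitions, $\kappa_i$ is obtained from each of $\alpha_i$ and $\alpha_{i-1}$ by removing a vertical strip at every $\tau\in\cC^+$. At every self-dual $\tau$ the labels of $\pi_i$ and $\pi_{i-1}$ satisfy (\ref{strips}), and the underlying cuspidal characters have $m=1$.

\begin{Theorem}\label{main}
Let $G=G_n$ be a finite unitary group, or a finite orthogonal group of odd characteristic.
\begin{enumerate}
\item[1)] The $E_\t$, where $\t$ runs through the standard tableaux of all shapes, are pairwise orthogonal self-adjoint primitive idempotents of $\C G$ with sum $1$.
\item[2)] Every irreducible $\C G$-module $\pi$ has an orthogonal basis $\{f_\t\}$, labelled by the standard tableaux of shape $\pi$, such that
\[
\C G_i\,f_\t\cong\pi_i\quad\text{and}\quad Z_{i,\rho}f_\t=z_\rho(\kappa_i)f_\t
\]
for all $i$ and $\rho$. These conditions determine $f_\t$ up to a scalar, and $\C f_\t=E_\t\pi$.
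\item[3)] The Murphy operators and the centres of $\C G_1,\dots,\C G_n$ generate a maximal commutative subalgebra of $\C G$, with basis $\{E_\t\}$.
\end{enumerate}
\end{Theorem}
\begin{proof}
By \ref{split} the $Z_{i,\rho}$ with fixed $i$ commute on every irreducible $G_i$-module, so they commute. They lie in $\C G_i$ and centralize $\C G_{i-1}$. Hence the algebra $\mathcal A$ in 3) is commutative, and $E_\t\in\mathcal A$ is a product of commuting self-adjoint idempotents.

By \ref{split} again, $\pi$ is the orthogonal sum of the spaces $e_{\pi_{n-1}}J_{n,\kappa_n}\pi$. Such a space is one copy of $\pi_{n-1}$ if $(\pi_{n-1},\kappa_n,\pi)$ satisfies the conditions for a standard tableau, and it is zero otherwise. By induction on $n$, $\pi$ is the orthogonal sum of the lines $E_\t\pi$, where $\t$ has shape $\pi$. Since $E_\t$ annihilates all other irreducible modules, this proves 1). It also proves 2), because the numbers $z_\rho(\kappa)$ determine $\kappa$.

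Finally $\mathcal A$ acts diagonally in these bases and contains all $E_\t$. So it is the full diagonal subalgebra of $\C G=\bigoplus_\pi\End(\pi)$, which is maximal commutative.
\end{proof}

\begin{Example}
Let $G=GU_3(q)$ with $q>2$, and let $\tau\in\cC^+$ be a character of $\F_{q^2}^*$. The module $\pi=\tau\rtimes1$ has a one-dimensional fibre for each of the $q^3+1$ isotropic lines. The operator $Z_{3,\tau}$ projects onto the fibres over the $q+1$ isotropic lines of $V_2$. Its image is the irreducible principal series module $\sigma$ of $GU_2(q)$ attached to $\tau$. Its kernel is the permutation module on the cosets of $GU_1(q)$, which has dimension $q^3-q$, is multiplicity free and contains $\sigma$ as well. So $\sigma$ occurs twice in $\pi$, and the Murphy operator separates the two copies. Taking $\ell\nmid|G|$ we also see that the hypothesis on $b$ in \ref{modular} cannot be dropped.
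\end{Example}

For symplectic groups we fix, in every rank, coset representatives for the subgroups $P_{X_j}\leqslant G$ and $S_j\leqslant H$, and the usual bases of the Schr\"odinger models of the $\tilde\omega_t$. An orthogonal basis of a module for one of these subgroups then determines an orthogonal basis of the induced module. By \ref{GL} 4) every irreducible $GL_a$-module has a Gelfand--Tsetlin basis.

\begin{Theorem}\label{spbasis}
Let $q$ be odd. The following recursion on $n$ defines an orthogonal basis of every irreducible $\C Sp_{2n}(q)$-module $\pi=\alpha\rtimes\pi^\circ$, each vector being determined up to a scalar.
\begin{enumerate}
\item[1)] If $\alpha\neq1$, induce the tensor product of the bases of $\alpha$ and $\pi^\circ$.
\item[2)] If $\alpha=1$ and $n\geqslant1$, take for each constituent (\ref{irrH}) of $\Res^G_H\pi$ the basis induced from the tensor product of the bases of $\tilde\omega_t$ and $\sigma$, and form the union.
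\end{enumerate}
\end{Theorem}
\begin{proof}
The modules $\pi^\circ$ in 1) and $\sigma$ in 2) belong to symplectic groups of smaller rank. In 1) the induced module is irreducible, so its identification with $\pi$ is unique up to a scalar. In 2) each constituent has a unique embedding up to a scalar by \ref{free}, and distinct constituents are orthogonal. Invariant inner products on irreducible modules are unique up to a scalar, so orthogonality is preserved.
\end{proof}

We return to unitary and orthogonal groups and record what \ref{main} implies for their representations.

\begin{Cons}\leavevmode
\begin{enumerate}
\item[1)] The degree of every irreducible character, in particular of every unipotent character of $GU_n(q)$, is the number of standard tableaux of that shape.
\item[2)] If $\t$ has shape $\pi$, then $\C G\,E_\t\cong\pi$, and its standard basis spans the lines $E_\s\C G\,E_\t$. The $E_\t$ are given explicitly by the character values of the groups $G_i$ and $GL_k$. Choosing for each $\s$ of shape $\pi$ an element $g\in G$ with $E_\s gE_\t\neq0$ therefore gives a matrix representation affording $\pi$.
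\item[3)] As in Young's seminormal form, the action is local. Let $g\in G$ fix all basis vectors of $V$ except $v_i$ and $v_{i+1}$. Then $gf_\t$ is a linear combination of vectors $f_\s$ such that $\s$ and $\t$ differ at most in $\kappa_i$, $\pi_i$ and $\kappa_{i+1}$. Indeed $g$ lies in $G_{i+1}$ and centralizes $G_{i-1}$, so it commutes with all other factors of $E_\t$.
\end{enumerate}
\end{Cons}

\end{document}
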